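\documentclass[11pt,twoside]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\RP{\R^{+}}
\def\fg{{\mathfrak g}} \def\fu{{\mathfrak u}} \def\fk{{\mathfrak k}}
\def\fp{{\mathfrak p}} \def\fq{{\mathfrak q}} \def\fn{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\gR{\fg_{\R}} \def\kR{\fk_{\R}} \def\pR{\fp_{\R}}
\def\GR{G_{\R}} \def\KR{K_{\R}}
\def\cO{{\mathcal O}} \def\OR{\cO_{\R}} \def\cM{{\mathcal M}}
\def\cN{{\mathcal N}} \def\V{{\mathcal V}}
\def\ad{\mathop{\rm ad}\nolimits} \def\Ad{\mathop{\rm Ad}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits} \def\Im{\mathop{\rm Im}\nolimits}
\def\half{\tfrac12} \def\ovl{\overline} \def\wh{\widehat}
\def\al{\alpha} \def\be{\beta} \def\ga{\gamma} \def\de{\delta}
\def\ep{\varepsilon} \def\ze{\zeta} \def\la{\lambda} \def\La{\Lambda}
\def\vth{\vartheta} \def\rv{\rho^{\vee}}
\def\<{\langle} \def\>{\rangle}

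\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent{\bf Proof}\,\,}{\hfill$\Box$\medskip}

\title{\bfseries Instantons and the Vergne Homeomorphism\\
of a Real Semisimple Lie Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Vergne diffeomorphism makes a real nilpotent orbit into a complex
cone, and Brylinski's Triple Sum Formula relates this complex
structure to the linear functions on the orbit. Both results concern
one nilpotent orbit at a time.

We prove that the Vergne diffeomorphisms are restrictions of a single
semi-algebraic homeomorphism defined on the whole real Lie algebra,
and that the Triple Sum Formula holds everywhere. The closure of every
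real adjoint orbit is thereby identified with a complex algebraic
variety. In particular the real and symmetric nilpotent cones are
homeomorphic in all types; Chen and Nadler proved this in the
classical types. On the nilpotent cones, and more generally on the
elements with real eigenvalues, the map and its inverse are H\"older
continuous of exponent $1/h$, where $h$ is the Coxeter number.
\end{abstract}

\section{Introduction}\label{sec:1}

A real semisimple group can be studied through its own adjoint orbits,
or through the orbits of a complex symmetric pair. The first are
symplectic manifolds, and the second are complex varieties.
Quantization calls for both structures on one space. Sheaf theory
calls for more, namely a comparison which respects the way that orbits
degenerate into one another.

Let $\GR$ be a real form of a connected, simply-connected complex
semisimple group $G$. Fix a Cartan decomposition $\gR=\kR\oplus\pR$,
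with complexification $\fg=\fk\oplus\fp$, and let $\KR\subset K$ be
the connected groups corresponding to $\kR\subset\fk$. We write
$z\mapsto\ovl z$ for conjugation with respect to $\gR$ and
$\mu:\gR\to\kR$ for the projection. Let $\gR'\subset\gR$ and
$\fp'\subset\fp$ consist of the elements whose adjoint eigenvalues are
real. These sets contain the nilpotent cones $\cN_\R$ and $\cN_\fp$.

The Kostant-Sekiguchi correspondence \cite{Se} pairs each $\GR$-orbit
$\OR\subset\cN_\R$ with a $K$-orbit $Y\subset\cN_\fp$. Vergne
\cite{Ve} obtained a diffeomorphism $\V:\OR\to Y$ from Kronheimer's
instanton model \cite{Kr1} of a complex nilpotent orbit. Brylinski
\cite{Br} studied the resulting Kaehler structure on $\OR$, whose
Kaehler form is the Kirillov-Kostant-Souriau (KKS) form. Her Triple
Sum Formula states that
\begin{equation}\label{eq:triple}
w=\mu(w)+\half\V(w)+\half\ovl{\V(w)}
\end{equation}
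for $w\in\OR$. It implies that the Hamiltonian functions attached to
$\pR$ are real parts of holomorphic functions.

For individual orbits the theory has since been extended well beyond
the nilpotent case. Kronheimer \cite{Kr2}, Biquard \cite{Bi1} and
Kovalev \cite{Ko} described all complex orbits by Nahm's equations,
and Biquard \cite{Bi2} proved that the resulting structures are
algebraic. Biquard \cite{Bi3} and Bielawski \cite{Bie1} extended
Vergne's construction to non-nilpotent real orbits. In particular,
every real orbit carries invariant Kaehler metrics for the KKS form
\cite{Bi3}. In these works the asymptotic behavior of the instantons
is fixed in advance.

Less is known about how the orbits fit together. Barbasch and Sepanski
\cite{BS} proved that the correspondence preserves the closure order.
The strongest result we know is that of Chen and Nadler \cite{CN}.
For $\fg$ of \emph{classical type} they used quiver varieties to
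construct a $\KR$-equivariant homeomorphism $\gR'\to\fp'$ which is
real analytic on orbits. This shows, in the classical types, that
corresponding orbit closures have the same singularities. Their
theorem covers neither the exceptional types nor elements with
non-real eigenvalues.

Our main result, Theorem \ref{thm:main}, removes both restrictions.
Since $\gR$ and $\fp$ have different dimensions in general, the target
has to be changed. For $\ga\in i\kR$ let $\fq_\ga$ be the sum of the
eigenspaces of $\ad\ga$ with non-negative eigenvalue. For every $\gR$
we construct a $(\KR\times\RP)$-equivariant semi-algebraic
homeomorphism
\begin{equation}\label{eq:phat}
\gR\longrightarrow
\wh\fp=\{(\ga,x)\in i\kR\times\fp'\mid x\in\fq_\ga\},
\qquad w\mapsto(\ga(w),\V(w)).
\end{equation}
The map $\V$ agrees with Vergne's on each nilpotent orbit and
satisfies (\ref{eq:triple}) on all of $\gR$. Each orbit closure in
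$\gR$ goes to a complex algebraic variety. The locus $\ga=0$ gives a
homeomorphism $\gR'\to\fp'$, and so $\cN_\R\to\cN_\fp$, in all types.

We also obtain a modulus of continuity, which appears to be new
already for matrices. Let $h$ be the largest Coxeter number of a
simple ideal of $\fg$. Then
\begin{equation}\label{eq:holder}
|\V(w)-\V(w')|\le C\,(|w|+|w'|)^{1-1/h}\,|w-w'|^{1/h}
\end{equation}
on $\gR$, and the inverse map $\fp'\to\gR'$ obeys the same estimate.
For split simple $\gR$, no exponent larger than $2/(h-1)$ is possible,
even on $\cN_\R$. We do not determine the best exponent.

The method is to consider all solutions of Nahm's equations on the
half-line at once. In \S\ref{sec:2} we prove a decay estimate which is
uniform over these solutions. In \S\ref{sec:3} we compare two
solutions, by a quantitative form of a convexity argument of Donaldson
\cite{D}. In \S\ref{sec:4} we construct all matrix solutions from the
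quivers of Kraft-Procesi \cite{KP} and Kobak-Swann \cite{KS}. Quivers
of this kind also underlie \cite{CN}. Families of them, and of Nahm
moduli spaces, occur in hyperkaehler implosion \cite{DKS,DKR}.

The exceptional algebras are reached in \S\ref{sec:5}. The point is
that Nahm's equations, unlike the quivers, are functorial in the Lie
algebra. Uniqueness then forces a matrix solution with boundary data
in $\fg$ to take its values in $\fg$. We pass to the real form in
\S\ref{sec:6}, and we bound the H\"older exponent from above in
\S\ref{sec:7}. The known facts about single orbits which we need are
reproved along the way.

\section{Instantons on the Half-Line}\label{sec:2}

In this section we introduce the space of all instantons and estimate
their decay.

Let $U\subset G$ be the compact real form with Lie algebra
$\fu=\kR\oplus i\pR$. Let $z\mapsto z^*$ be the antilinear map of
$\fg$ which equals $-1$ on $\fu$. The Killing form $(\,,\,)$ gives a
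Hermitian inner product $\<z,z'\>=(z,z'^*)$ with norm $|z|$. Operator
norms are written $\|\cdot\|$. The letter $C$ denotes various
positive constants, which depend only on $\fg$ outside of
\S\ref{sec:4}.

Nahm's equations for $T=(T_1,T_2,T_3)\in\fu^3$ are
\begin{equation}\label{eq:nahm}
\dot T_1=[T_2,T_3],\qquad \dot T_2=[T_3,T_1],\qquad
\dot T_3=[T_1,T_2].
\end{equation}
By an \emph{instanton} we mean a solution defined for all $t\ge0$. We
identify an instanton with its initial value, so that the instantons
form a subset $\cM\subset\fu^3$. This set is stable under
automorphisms of $\fu$, under rotation of the three components by
$SO(3)$, and under the scaling $T(t)\mapsto cT(ct)$, $c\in\RP$. In
terms of $H=-iT_1\in i\fu$ and $\be=T_2+iT_3\in\fg$, the equations are
\begin{equation}\label{eq:Hbeta}
\dot\be=-[H,\be],\qquad \dot H=-\half[\be,\be^*].
\end{equation}

The instantons of \cite{Kr1} and \cite[\S5]{Br} are solutions of
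$\frac{d}{ds}A_a=-2A_a-[A_b,A_c]$. The substitution
$T_a(e^{-2s})=\half e^{2s}A_a(s)$ turns them into elements of $\cM$
which tend to $0$ at infinity. The three moment maps of
\cite[\S5]{Br} become $T_1(0),T_2(0),T_3(0)$.

The first lemma is standard, and it holds for any compact Lie algebra
with an invariant inner product.

\begin{lemma}\label{lem:basic}
Along an instanton each $|T_a|$ is non-increasing, and the differences
$|T_a|^2-|T_b|^2$ are constant. As $t\to\infty$, $T(t)$ tends to a
commuting triple $(\tau_1,\tau_2,\tau_3)$. The set $\cM$ is closed in
$\fu^3$.
\end{lemma}
\begin{proof}
The system (\ref{eq:nahm}) is the gradient flow of
$\varphi=\<T_1,[T_2,T_3]\>$, and $\frac d{dt}|T_a|^2=2\varphi$ for each
$a$. For $T\ne0$ the function $N=|T|^2$ satisfies
$\ddot N=6|\dot T|^2\ge\frac32\dot N^2/N$. This says that $N^{-1/2}$
is concave. A positive concave function on the half-line is
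non-decreasing, and so $\varphi\le0$. The bound $|T(t)|\le|T(0)|$
shows that a limit of instantons cannot blow up in finite time.
Finally, a bounded gradient trajectory of a real analytic function
converges to a critical point \cite{L}, and the critical points of
$\varphi$ are the commuting triples.
\end{proof}

Put $H_\infty=-i\tau_1$. Fix a maximal abelian subspace
$\fa\subset i\fu$, with simple roots $\al_j$ and fundamental weights
$\varpi_j$. Define $\rv\in\fa$ by $\al_j(\rv)=1$ for all $j$. Let
$\La(t)$ and $\La_\infty$ be the dominant elements of $\fa$ conjugate
to $H(t)$ and $H_\infty$.

\begin{proposition}\label{prop:decay}
For every instanton, every $j$ and every $t>0$ we have
$\varpi_j(\La(t))\le\varpi_j(\La_\infty+\rv/t)$. Consequently
\begin{equation}\label{eq:decay}
|H(t)|\le|H_\infty|+\frac{|\rv|}{t},\qquad
\|\ad H(t)\|\le\|\ad H_\infty\|+\frac{h-1}{t}.
\end{equation}
\end{proposition}
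\begin{proof}
Fix $\ep>0$ and let
\[
M=\sup_{j,\;t\ge0}\ t\left(
\frac{\varpi_j(\La(t)-\La_\infty)}{\varpi_j(\rv)}-\ep\right).
\]
For the first assertion it suffices to prove $M\le1$. Suppose $M>0$.
The expression in parentheses is continuous, and it is negative for
large $t$. So the supremum is attained at some $j=k$ and $t=t_0>0$.
Put $\nu(t)=\La_\infty+(\ep+M/t)\rv$. Then
$\varpi_j(\La(t))\le\varpi_j(\nu(t))$ always, with equality at
$(k,t_0)$. Thus $\nu(t_0)-\La(t_0)$ is a non-negative combination of
the simple coroots $\al_j^\vee$, $j\ne k$. It follows that
\begin{equation}\label{eq:alk}
\al_k(\La(t_0))\ge\al_k(\nu(t_0))\ge M/t_0 .
\end{equation}

After conjugating by a constant element of $U$ we may assume
$H(t_0)=\La(t_0)$. Let $y\in\fa$ be dual to $\varpi_k$ and put
$f(t)=\<y,H(t)\>$. Since $y$ is dominant, the function $\<y,\cdot\>$
attains its maximum on a $U$-orbit at the dominant element. So
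$f\le\varpi_k(\nu)$, with equality at $t_0$. Writing
$c=\varpi_k(\rv)>0$, we get
\begin{equation}\label{eq:touch}
\dot f(t_0)=-Mc/t_0^2,\qquad \ddot f(t_0)\le2Mc/t_0^3 .
\end{equation}
On the other hand, let $\be_\al$ be the root components of $\be$. Then
(\ref{eq:Hbeta}) gives
\[
\dot f=-\half\sum_\al\al(y)|\be_\al|^2,\qquad
\ddot f(t_0)=\sum_\al\al(y)\,\al(\La(t_0))\,|\be_\al(t_0)|^2 .
\]
A root with $\al(y)\ne0$ involves $\al_k$, so that
$\al(y)\al(\La)\ge|\al(y)|\al_k(\La)$. Hence
$\ddot f(t_0)\ge2\al_k(\La(t_0))|\dot f(t_0)|\ge2M^2c/t_0^3$ by
(\ref{eq:alk}). Comparison with (\ref{eq:touch}) gives $M\le1$.

Now $\La'=\La_\infty+\rv/t$ and $\La=\La(t)$ are dominant, and
$\La'-\La$ is a non-negative combination of simple coroots. Pairing
this difference with $\La'+\La$ gives the first inequality in
(\ref{eq:decay}). Evaluating on it the highest root of each simple
ideal, which is dominant and of height at most $h-1$, gives the second.
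\end{proof}

\section{The Weight of an Instanton}\label{sec:3}

We next attach algebraic boundary data to an instanton, and we show
that these data determine it.

Let $X=U\backslash G$ be the symmetric space, with distance
$d(Ug,Ue^\xi g)=|\xi|$ for $\xi\in i\fu$. It is complete,
simply-connected and non-positively curved. So $d$ is convex on
$X\times X$ and smooth off the diagonal; see \cite{BH}. A
\emph{frame} for an instanton is a path $g(t)\in G$ with
$\dot gg^{-1}=-H$. Then $\Ad(g^{-1})\be$ is constant. Following
\cite{D}, we study the path $p(t)=Ug(t)$ in $X$.

\begin{lemma}\label{lem:compare}
Let $T,T'$ be instantons with frames $g,g'$. Put
$d(t)=d(p(t),p'(t))$ and $\de=\Ad(gg'^{-1})\be'-\be$. Then
$\dot\de=-[H,\de]$, and wherever $d>0$ we have
\begin{equation}\label{eq:compare}
\ddot d\ge-|\de|\,(|\be|+|\de|)\qquad\hbox{and}\qquad
\ddot d\ge-|\de|^2\,(1+1/d).
\end{equation}
If $\de(0)=0$ then $d$ is convex on $[0,\infty)$.
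\end{lemma}
\begin{proof}
The equation for $\de$ holds because $\Ad(g^{-1})\de$ is constant.

Each $g\in G$ identifies $T_{Ug}X$ with $i\fu$. These identifications
are parallel along any path with $\dot gg^{-1}\in i\fu$. So $p$ has
velocity $-H$ and acceleration $\half[\be,\be^*]$. Write
$g'=ue^\xi g$ with $u\in U$ and $\xi\in i\fu$. Then $d=|\xi|$, and the
geodesic from $p$ to $p'$ is $s\mapsto Ue^{s\xi}g$. Relative to
$e^\xi g$, the acceleration of $p'$ is $\half[b,b^*]$, where
$b=\Ad(u^{-1})\be'=e^{\ad\xi}(\be+\de)$. The Hessian of the distance
is non-negative, and so
\begin{equation}\label{eq:dd}
2d\,\ddot d\ \ge\ \<\xi,[b,b^*]-[\be,\be^*]\>
=\sum_a a\left(e^{2a}|\be_a+\de_a|^2-|\be_a|^2\right).
\end{equation}
Here $a$ runs over the eigenvalues of $\ad\xi$, so that $|a|\le d$,
and the subscripts denote components in the eigenspaces.

The first bound in (\ref{eq:compare}) follows from $ae^{2a}\ge a$. For
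the second, regard a term of (\ref{eq:dd}) with $a\ne0$ as a quadratic
function of $\be_a$. Its leading coefficient $a(e^{2a}-1)$ is
positive, and its minimum value is
\[
-\frac{a}{1-e^{-2a}}\,|\de_a|^2\ \ge\ -(\half+|a|)\,|\de_a|^2 .
\]
Summing over $a$ gives the bound. Finally, a non-negative continuous
function is convex if it is convex on each interval where it is
positive.
\end{proof}

For $\ga\in i\fu$, let $\fg^\ga$ be the centralizer of $\ga$ and let
$\fn_\ga$ be the sum of the eigenspaces of $\ad\ga$ with positive
eigenvalue. Then $\fq_\ga=\fg^\ga\oplus\fn_\ga$ is the Lie algebra of a
parabolic subgroup $Q_\ga$. We write $x^\circ$ for the component in
$\fg^\ga$ of $x\in\fq_\ga$, and we set
\[
\wh\fg=\{(\ga,x)\in i\fu\times\fg\mid x\in\fq_\ga\}.
\]
From now on frames satisfy $g(0)=1$ unless we say otherwise. The next
proof is a uniform version of the ray approximation of Kaimanovich
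\cite{Ka}.

\begin{proposition}\label{prop:weight}
For each instanton $T$ there is a unique $\ga\in i\fu$, called the
\emph{weight} of $T$, such that $d(p(t),Ue^{-t\ga})=o(t)$. We have
$|\ga|=|\tau_1|$ and $\be(0)\in\fq_\ga$. The weight is a continuous
function on $\cM$.
\end{proposition}
\begin{proof}
Distinct geodesics issuing from one point of $X$ diverge at least
linearly, and this gives uniqueness. By scaling, we may work on the
set $|T(0)|\le1$. Put $a=|H_\infty|\le1$.

Apply Lemma \ref{lem:compare} to $T$ and its translate $T(t+s)$, the
latter with frame $g(t+s)$. Then $\de=0$, so $d(p(t),p(t+s))$ is convex
in $t$. It tends to $as$, because
$g(t+s)g(t)^{-1}\to e^{-sH_\infty}$, and hence it is non-increasing.
Together with (\ref{eq:decay}) this gives, for $0\le s\le t$,
\[
a(t-s)\le d(p(s),p(t))\le a(t-s)+L,\qquad L=C\log(2+t).
\]

For $t\ge1$ let $\ell_t(s)=Ue^{-s\ga_t}$ be the geodesic with
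$\ell_t(t)=p(t)$. Let $s=\theta t$ with $0\le\theta\le1$. Comparison
of the triangle $p(0),p(s),p(t)$ with a Euclidean one gives
\begin{align*}
d(p(s),\ell_t(s))^2
&\le(1-\theta)(as+L)^2+\theta(a(t-s)+L)^2-\theta(1-\theta)a^2t^2\\
&\le tL+L^2\ \le\ Ct^{4/3}.
\end{align*}
So $d(\ell_t(t),\ell_{t'}(t))\le Ct^{2/3}$ for $t\le t'\le2t$. By
convexity of the distance,
\[
d(\ell_t(s),\ell_{t'}(s))\le Cs\,t^{-1/3}\qquad(0\le s\le t).
\]
Summing a geometric series, we get the same bound for all $t'\ge t$.
Letting $s\to0$ gives $|\ga_t-\ga_{t'}|\le Ct^{-1/3}$. Thus $\ga_t$
converges to some $\ga$, uniformly in $T$. Each $\ga_t$ is continuous
in $T$, and hence so is $\ga$. Taking $s=t$ and $t'\to\infty$ gives
$d(p(t),Ue^{-t\ga})\le Ct^{2/3}$. Also $|\ga|=\lim|\ga_t|=a$.

Finally $\Ad(e^{-t\ga})\be(0)=\Ad(g(t)e^{t\ga})^{-1}\be(t)$ has norm
at most $e^{o(t)}$. So $\be(0)\in\fq_\ga$.
\end{proof}

\begin{corollary}\label{cor:Psi}
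The map
\begin{equation}\label{eq:Psi}
\Psi:\cM\to\wh\fg,\qquad T\mapsto(\ga,\be(0))
\end{equation}
is continuous, injective and proper. It commutes with scaling and with
all homomorphisms $\fu\to\fu'$ of compact semisimple Lie algebras.
\end{corollary}
\begin{proof}
If $\Psi(T)=\Psi(T')$, then $d(p(t),p'(t))$ is convex, vanishes at
$t=0$, and is $o(t)$. So $p=p'$, and hence $H(0)=H'(0)$. Properness
holds because $\cM$ is closed and, at $t=0$,
\begin{equation}\label{eq:proper}
|T_1|^2=|T_2|^2+|\tau_1|^2-|\tau_2|^2\le|\be|^2+|\ga|^2 .
\end{equation}
A homomorphism carries instantons to instantons and frames to frames,
and it induces a Lipschitz map of symmetric spaces. So it respects
weights. The statement about scaling is clear.
\end{proof}

The map $\Psi$ and Corollary \ref{cor:Psi} extend to the unitary Lie
algebra $\fu(V)$ of a Hermitian vector space $V$. Indeed the scalar
part of an instanton is constant, and we simply add the scalar part of
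$H$ to the weight.

\section{The Quiver Model for Matrix Instantons}\label{sec:4}

In this section we invert $\Psi$ for $\fu(V)$ by solving a
finite-dimensional minimization problem. Here $|A|$ denotes the
Hilbert-Schmidt norm of a linear map.

Fix \emph{parameters} $(c_k,\la_k)\in\R\times\C$, $k=1,\dots,m$.
Consider Hermitian spaces $V_0=V,V_1,\dots,V_m=0$ and linear maps
$A_k:V_k\to V_{k-1}$ and $B_k:V_{k-1}\to V_k$. We call these data a
\emph{chain} if there are operators $\be_k,H_k$ on $V_k$ such that,
for $k=1,\dots,m$,
\begin{equation}\label{eq:chain}
\begin{array}{ll}
\be_{k-1}=\la_k+A_kB_k,\quad&
H_{k-1}=c_k+\half(A_kA_k^*-B_k^*B_k),\\[3pt]
\be_k=\la_k+B_kA_k,&
H_k=c_k+\half(A_k^*A_k-B_kB_k^*).
\end{array}
\end{equation}
These are the hyperkaehler moment map equations for
$\prod_{k\ge1}U(V_k)$. Put
\[
\mu_k=A_{k+1}A_{k+1}^*+B_kB_k^*-A_k^*A_k-B_{k+1}^*B_{k+1}
\qquad(0\le k\le m),
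\]
where undefined terms are omitted. The two expressions for $H_k$ agree
if and only if
\begin{equation}\label{eq:real}
\mu_k=2(c_k-c_{k+1})\qquad(1\le k<m).
\end{equation}
We write $\be=\be_0$ and $n_k=\dim V_{k-1}-\dim V_k$.

A chain is \emph{irreducible} if there is no non-zero family of
subspaces $N_k\subset V_k$, with $N_0=0$, which is stable under all
the $A_k,B_k$ and their adjoints.

Suppose $c_1\le\dots\le c_m$, and let $\bar k$ be the largest index
with $c_{\bar k}=c_k$. If all $A_k$ are injective, we use them to view
$V_0\supset V_1\supset\cdots$ as a flag in $V$, each member of which
has its own inner product. Then $\be_k$ is the restriction of $\be$,
and $B_k$ is that of $\be-\la_k$. We call the chain \emph{standard} if
in addition
\begin{equation}\label{eq:standard}
V_k=(\be-\la_k)V_{k-1}+V_{\bar k}\qquad(1\le k\le m).
\end{equation}

For a standard chain, let $\ga$ be the Hermitian operator on $V$ equal
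to $c_k$ on $V_{k-1}\cap V_k^\perp$, where $\perp$ refers to the inner
product of $V$. Then $\be\in\fq_\ga$, and $V_{\bar k}$ is the sum of
the eigenspaces of $\ga$ with eigenvalue greater than $c_k$. We call
$(\ga,\be)$ the \emph{pair} of the chain.

The \emph{type} of a pair consists of the eigenvalues of $\ga$ and the
Jordan form of $\be^\circ$ on each eigenspace. For a standard chain it
is determined by the parameters and dimensions. Indeed, by
(\ref{eq:standard}):
\begin{quote}
$(*)$\quad If $(c_k,\la_k)$ occurs exactly $r$ times among the first
$k$ parameters, then $n_k$ is the number of Jordan blocks of
$\be^\circ$ on $\ker(\ga-c_k)$ with eigenvalue $\la_k$ and size at
least $r$. These numbers account for all of $V$.
\end{quote}

\begin{lemma}\label{lem:irr}
A chain with $c_1\le\dots\le c_m$ is standard if and only if it is
irreducible.
\end{lemma}
\begin{proof}
Injectivity of the $A_k$ implies irreducibility. For the converse, let
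$(N_k)$ be any family stable under the $A_k$ and $B_k$, and let
$P=\bigoplus P_k$ be the orthogonal projection onto it. Then
\begin{equation}\label{eq:trace}
\sum_{k=0}^m\tr P_k\mu_k=-\sum_{k=0}^m\tr(1-P_k)\mu_k
=\sum_{D}|PD(1-P)|^2,
\end{equation}
where $D$ runs over the maps $A_k,B_k$. So if this number is $\le0$,
the family is stable under the adjoints as well.

First take $N_0=0$ and $N_k=\ker(A_1\cdots A_k)$. This family is
stable because
$A_1\cdots A_kB_k=(\be-\la_k)A_1\cdots A_{k-1}$. The first sum in
(\ref{eq:trace}) is $\le0$ by (\ref{eq:real}). So all $N_k$ vanish,
and the $A_k$ are injective.

Next take $N_0=V$ and $N_k=(\be-\la_k)N_{k-1}+V_{\bar k}$. These
spaces are $\be$-stable and decreasing, so they form a stable family.
For $1\le k<m$, either $\mu_k=0$, or else $k=\bar k$ and $N_k=V_k$.
So the second sum in (\ref{eq:trace}) vanishes. Irreducibility,
applied to the orthogonal complements of the $N_k$, now gives
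$N_k=V_k$ for all $k$. This is (\ref{eq:standard}).
\end{proof}

The flow in the next proof is given by the Basu-Harvey-Terashima
equations. Its relation to Nahm's equations, for one pair of maps, is
explained by Bielawski \cite{Bie2}.

\begin{proposition}\label{prop:flow}
For a standard chain with pair $(\ga,\be)$, the operators
$(H_0,\be_0)$ are the initial value of an instanton of weight $\ga$.
\end{proposition}
\begin{proof}
Let each pair $(A,B)=(A_k,B_k)$ evolve by
\[
\dot A=\half(B^*BA-ABB^*),\qquad \dot B=\half(BAA^*-A^*AB).
\]
Differentiation shows that the right hand sides in each row of
(\ref{eq:chain}) solve (\ref{eq:Hbeta}). The two expressions for
$(H_k,\be_k)$ agree at $t=0$, so they agree as long as the flow
exists. Thus we have a path of chains. Moreover
\begin{equation}\label{eq:Adot}
\dot A_k=-H_{k-1}A_k+A_kH_k .
\end{equation}

Put $L_k(s)=\be_k+2sH_k-s^2\be_k^*$ and
$l_k(s)=\la_k+2sc_k-s^2\bar\la_k$. By (\ref{eq:chain}),
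$L_{k-1}-l_k$ and $L_k-l_k$ are the products of $A_k-sB_k^*$ and
$B_k+sA_k^*$ in the two possible orders. Therefore, at all times,
\begin{equation}\label{eq:spec}
\det(y-L_k(s))=\prod_{j>k}(y-l_j(s))^{n_j}.
\end{equation}
In particular $\be_0$ has the eigenvalues $\la_j$ with multiplicities
$n_j$. For $S=\sum(|A_k|^2+|B_k|^2)$ we find, using
$\tr A_kB_k=\tr B_kA_k$ and Schur's inequality,
\[
\dot S=2\sum_k\left(|B_kA_k|^2-|A_kB_k|^2\right)
=2\Big(\sum_kn_k|\la_k|^2-|\be_0|^2\Big)\le0 .
\]
So the flow exists for all $t\ge0$ and is bounded, and every
$(H_k,\be_k)$ is an instanton.

At $t=\infty$ the three coefficients of $L_k(s)$ are simultaneously
diagonalizable. So (\ref{eq:spec}) shows that the eigenvalues of
$H_k(\infty)$ are among the $c_j$, $j>k$. The frame $g_k$ of the
$k$-th instanton therefore satisfies
$\|g_k(t)\|\le e^{-c_{k+1}t+o(t)}$. By (\ref{eq:Adot}),
\[
g_0(t)A_1(0)\cdots A_k(0)=A_1(t)\cdots A_k(t)\,g_k(t).
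\]
Hence the restriction of $g_0(t)$ to $V_k\subset V$ satisfies the same
bound. It follows that $\|g_0(t)e^{t\ga}\|\le e^{o(t)}$. This matrix
has determinant $1$, since $\tr H_0=\tr\ga$ by (\ref{eq:spec}). So its
inverse is also bounded by $e^{o(t)}$, and $\ga$ is the weight.
\end{proof}

We now produce standard chains by the variational method of
Kempf-Ness \cite{KN} and King \cite{Ki}. Given a Hermitian operator
$\ga$ on $V$ and $\be\in\fq_\ga$, form a list of parameters as
follows. Go through the eigenvalues $c$ of $\ga$ in increasing order.
For each $c$, list the pairs $(c,\la)$, where $\la$ runs in any order
through the roots, with multiplicity, of the minimal polynomial of
$\be^\circ$ on $\ker(\ga-c)$. The length $m$ of the list is at most
$\dim V$.

\begin{proposition}\label{prop:exist}
There is a standard chain with these parameters and with pair
$(\ga,\be)$. It is unique up to isometries of $V_1,\dots,V_m$. In a
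real analytic family of pairs of constant type, it can locally be
chosen to vary real analytically.
\end{proposition}
\begin{proof}
The subspaces $V_{\bar k}$ are prescribed by $\ga$, and then
(\ref{eq:standard}) determines all the $V_k$. This is consistent at
$k=\bar k$ by the choice of the list. Let $A_k$ be the inclusion and
let $B_k=\be-\la_k$. It remains to choose inner products so that
(\ref{eq:real}) holds.

Start with the inner products induced from $V$. For $u_k\in GL(V_k)$,
with $u_0=1$, put $A_k^u=u_{k-1}A_ku_k^{-1}$ and
$B_k^u=u_kB_ku_{k-1}^{-1}$. Define
\begin{equation}\label{eq:F}
F=S+4\sum_{k=1}^{m-1}(c_{k+1}-c_k)\log|\det u_k|,\qquad
S=\sum_k\left(|A_k^u|^2+|B_k^u|^2\right).
\end{equation}
This is a function on the space
$\prod_{k\ge1}U(V_k)\backslash GL(V_k)$ of inner products. Consider a
geodesic $e^{s\xi}u$, with $\xi_k$ Hermitian and $\xi_0=0$. The first
derivative of $F$ along it is
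$2\sum\tr\xi_k(\mu_k+2c_{k+1}-2c_k)$, with $\mu_k$ evaluated at
$(A^u,B^u)$. So the critical points are the solutions of
(\ref{eq:real}). The second derivative is at least
$4\sum|\xi_{k-1}A_k^u-A_k^u\xi_k|^2$. This is positive for $\xi\ne0$,
because $\xi_0=0$ and the $A_k$ are injective.

We claim that the sublevel sets of $F$ are compact. We have
$|u_k^{-1}|=|A_1^u\cdots A_k^u|\le S^{k/2}$. Since $c_{k+1}\ge c_k$,
this gives $F\ge S-C\log(2+S)$ with $C$ independent of $u$. So on a
sublevel set $S$ and all $u_k^{-1}$ are bounded. If $c_{k+1}>c_k$,
then $\det u_k$ is bounded by (\ref{eq:F}), and hence $u_k$ is bounded.
Thus all the $u_{\bar k}$ are bounded. For the other indices we have
\[
u_k|_{V_{\bar k}}=A_{k+1}^u\cdots A_{\bar k}^u\,u_{\bar k},\qquad
u_kB_k=B_k^u\,u_{k-1}.
\]
By (\ref{eq:standard}) and induction on $k$, all $u_k$ are bounded.
This proves the claim.

So $F$ has exactly one critical point, and it is a non-degenerate
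minimum. In an analytic family of constant type, the $V_k$ have
constant dimensions and form analytic vector bundles. The last
assertion then follows from the implicit function theorem.
\end{proof}

We will need the effect on chains of the rotation
\begin{equation}\label{eq:R}
R(T_1,T_2,T_3)=(T_2,-T_1,T_3).
\end{equation}
It replaces $(H,\be)$ by $H'=(\be-\be^*)/2i$ and
$\be'=\half(\be+\be^*)-iH$. Expanding the products in
(\ref{eq:chain}), we obtain

\begin{lemma}\label{lem:rot}
If $(A_k,B_k)$ is a chain, then
\begin{equation}\label{eq:rot}
A_k'=(A_k+iB_k^*)/\sqrt2,\qquad B_k'=(B_k-iA_k^*)/\sqrt2
\end{equation}
is a chain with parameters $c_k'=\Im\la_k$ and
$\la_k'=\Re\la_k-ic_k$. Its operators $(H_k',\be_k')$ are obtained
from $(H_k,\be_k)$ by applying $R$. It is irreducible if the original
chain is.
\end{lemma}

\section{The Kronheimer Model of a Complex Semisimple Lie
Algebra}\label{sec:5}

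We return to a general $\fg$ and describe the whole space $\cM$. For
instantons with prescribed asymptotics, descriptions of this kind are
due to \cite{Kr1,Kr2,Bi1,Ko}.

\begin{theorem}\label{thm:Psi}
The map $\Psi:\cM\to\wh\fg$ is a semi-algebraic homeomorphism.
\end{theorem}
\begin{proof}
By Corollary \ref{cor:Psi}, we need only show that $\Psi$ is onto and
has a semi-algebraic graph. For $\fu(V)$ it is onto by Propositions
\ref{prop:flow} and \ref{prop:exist}. As $\Psi$ is injective, its
graph consists exactly of the data $(H_0,\be_0;\ga,\be)$ of standard
chains of length at most $\dim V$. There are finitely many possible
dimension vectors, so this set is semi-algebraic by the
Tarski-Seidenberg Theorem. The graph for $\fu$ is the inverse image of
the graph for $\fu(V)$ under any faithful unitary representation. So
it too is semi-algebraic.

To prove surjectivity for $\fu$ we may assume that $\fg$ is simple.
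View $\fg$ as a subalgebra of $E=\mathop{\rm End}V$ by a non-trivial
irreducible representation, unitary on $\fu$. Given
$(\ga,\be)\in\wh\fg$, let $T$ be the $\fu(V)$-valued instanton with
$\Psi(T)=(\ga,\be)$. It is traceless, as $\ga$ and $\be$ are.

Let $r$ be the unitary operator on $E$ which is $1$ on $\fg$ and $-1$
on $\fg^\perp$. It commutes with $\ad_E\ga$ and $\ad_E\be$. By
functoriality, the $\fu(E)$-valued instantons $\ad_ET$ and
$r(\ad_ET)r^{-1}$ have the same image under $\Psi$. So they are equal,
which means that each $T_a(t)$ normalizes $\fg$. All derivations of
$\fg$ are inner, so by Schur's Lemma the normalizer of $\fg$ in $E$ is
$\fg\oplus\C$. Being traceless and skew-Hermitian, $T_a(t)$ lies in
$\fu$. Thus $T\in\cM$, and $\Psi(T)=(\ga,\be)$ by functoriality again.
\end{proof}

In particular each $z\in\fg$ equals $T_2(0)+iT_3(0)$ for exactly one
instanton of weight $0$. We define
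\begin{equation}\label{eq:zeta}
\ze:\fg\to\fu,\qquad \ze(z)=T_1(0).
\end{equation}
On every nilpotent orbit this is Kronheimer's third moment map, called
$\ze_{\mathbf I}$ in \cite[\S7]{Br}. The proof above shows that in all
types $\ze(z)$ can be computed by minimizing (\ref{eq:F}) in any
faithful representation.

\begin{theorem}\label{thm:holder}
For all $z,z'\in\fg$ we have
\[
|\ze(z)-\ze(z')|\le C\,(|z|+|z'|)^{1-1/h}\,|z-z'|^{1/h}.
\]
\end{theorem}
\begin{proof}
By homogeneity we may assume $|z|+|z'|=1$. Put $\ep=|z-z'|\le1$ and
$v=|\ze(z)-\ze(z')|$, and assume $v>0$. We apply Lemma
\ref{lem:compare} to the two instantons of weight $0$. By
(\ref{eq:proper}) and Lemma \ref{lem:basic}, $|H|\le1$ and $|\be|\le1$
for all $t$. By (\ref{eq:decay}), $\|\ad H\|\le\min(1,(h-1)/t)$. As
$\dot\de=-[H,\de]$, we get
\[
|\de(t)|\le C\ep\,(1+t)^{h-1}.
\]

We have $d(0)=0$ and $\dot d(0+)=v$. On the other hand
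$|\dot d|\le|H|+|H'|\le C/t$. So there is a first time $t_1$ at which
$\dot d=v/2$, and $t_1\le C/v$. On $(0,t_1]$ we have $d\ge vt/2$.
Integrate $\ddot d$ over this interval, using the first bound in
(\ref{eq:compare}) for $t\le1$ and the second for $t\ge1$. Since
$h\ge2$, the result is
\[
\frac v2\ \le\ C\ep+C\ep^2\int_0^{t_1}t^{2h-2}
\Big(1+\frac1{vt}\Big)\,dt\ \le\ C\ep+C\ep^2v^{1-2h}.
\]
Hence $v\le C\ep$ or $v^{2h}\le C\ep^2$. In both cases
$v\le C\ep^{1/h}$.
\end{proof}

Next we change the complex structure by the rotation (\ref{eq:R}).
Define
\begin{equation}\label{eq:Theta}
\Theta:\fg\to\wh\fg,\qquad \Theta(z)=\Psi R\,\Psi^{-1}(0,z).
\end{equation}
The second component of $\Theta(z)$ is $\half(z+z^*)-\ze(z)$. Let
$\wh\fg'$ be the set of $(\ga,x)\in\wh\fg$ such that $\ad x$ has real
eigenvalues. For an adjoint orbit $\cO\subset\fg$ put
\[
\wh\cO=\{(\ga,x)\in\wh\fg'\mid i\ga+x^\circ\in\cO\}.
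\]

For $(\ga,x)\in\wh\fg'$, the element $x^\circ$ commutes with $\ga$ and
has the same eigenvalues as $x$. So $i\ga$ is the elliptic part of
$i\ga+x^\circ$, and $\cO$ determines the $G$-conjugacy class of
$(\ga,x^\circ)$. Also, $G$-conjugate elements of $i\fu$ are
$U$-conjugate. Hence for any $(\ga,x)\in\wh\cO$ we have
\begin{equation}\label{eq:Ohat}
\wh\cO=U\times_{U^\ga}(G^\ga\cdot x^\circ+\fn_\ga)
=G\times_{Q_\ga}(G^\ga\cdot x^\circ+\fn_\ga),
\end{equation}
where superscripts $\ga$ denote centralizers. In this way $\wh\cO$ is
a complex submanifold of $G/Q_\ga\times\fg$. The KKS form on $\cO$ is
$\Sigma([a,z],[b,z])=(z,[a,b])$.

\begin{theorem}\label{thm:Theta}
The map $\Theta$ is a $(U\times\RP)$-equivariant semi-algebraic
homeomorphism of $\fg$ onto $\wh\fg'$. It restricts to a real analytic
diffeomorphism of each orbit $\cO$ onto $\wh\cO$, which carries
$\Re\Sigma$ to a Kaehler form.
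\end{theorem}
\begin{proof}
For $T\in\cM$, the path $-T_1+iT_3$ stays in one adjoint orbit and
tends to $-\tau_1+i\tau_3$. Since $\tau_1$ and $\tau_3$ commute, its
eigenvalues are real exactly when $\tau_1=0$, that is, when $T$ has
weight $0$. The first assertion now follows from Theorem
\ref{thm:Psi}.

Let $z\in\cO$ and $\Theta(z)=(\ga,x)$. In a unitary representation $V$
of $U$, take a standard chain for $(0,z)$, with the eigenvalues
ordered so that $\Im\la_k$ is non-decreasing. By Lemmas \ref{lem:irr}
and \ref{lem:rot}, the rotated chain is standard, with parameters
$(\Im\la_k,\Re\la_k)$. Its pair is $(\ga,x)$ by Proposition
\ref{prop:flow}. The two chains have the same dimensions, so $(*)$
shows that $z$ and $i\ga+x^\circ$ have the same Jordan form on $V$.

Two elements of $\fg$ which are similar in every finite-dimensional
representation are $G$-conjugate \cite{Ga}. So
$\Theta(\cO)\subset\wh\cO$. The sets $\wh\cO$ are disjoint and $\Theta$
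is onto $\wh\fg'$, so equality holds.

Now take $V=\fg$. By Proposition \ref{prop:exist}, the chain can
locally be chosen analytically in $z\in\cO$. The pair of the rotated
chain is then analytic as well. Conversely the type of $(\ga,x)$ is
constant on $\wh\cO$, so $\Psi^{-1}$, and with it $\Theta^{-1}$, is
analytic there. The same arguments apply to the $GL(V)$-orbit
$Z\supset\cO$ of $z$.

By Proposition \ref{prop:exist}, $Z$ is the quotient of the set of
irreducible chains with the given parameters and dimensions by the
free action of $\prod_{k\ge1}U(V_k)$. So $Z$ is a hyperkaehler
quotient \cite{HKLR}. Its holomorphic symplectic form is the reduction
of $\Omega=\sum\tr dA_k\wedge dB_k$. An element
$a\in\mathfrak{gl}(V)$ moves $(A_1,B_1)$ with velocity $(aA_1,-B_1a)$,
and the value of $\Omega$ on two such vectors is $\tr(z[a,b])$. Thus
the reduced form restricts to $\Sigma$ on $\cO$.

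Let $\mathbf J$ be the complex structure for which the $A_k',B_k'$ are
holomorphic. By (\ref{eq:rot}) its Kaehler form is
\[
\tfrac i2\sum_k\tr\left(dA_k'\wedge dA_k'^*+dB_k'\wedge dB_k'^*\right)
=\Re\Omega .
\]
The operator $x$ and the flag defined by $\ga$ are holomorphic
functions of $(A',B')$, invariant under $\prod_{k\ge1}GL(V_k)$. So
they embed $Z$ $\mathbf J$-holomorphically in the product of a flag
variety with $\mathfrak{gl}(V)$. The image of $\cO$ is the complex
submanifold $\wh\cO$. Hence $\cO$ is a Kaehler submanifold of
$(Z,\mathbf J)$, with Kaehler form $\Re\Sigma$.
\end{proof}

\section{The Vergne Homeomorphism and the Triple Sum
Formula}\label{sec:6}

We now restrict $\Theta$ to the real form. Let $\vth$ be the complex
linear Cartan involution of $\fg$.

\begin{lemma}\label{lem:conj}
For $z\in\fg$ we have $\ze(\ovl z)=-\vth\ze(z)$. If
$\Theta(z)=(\ga,x)$ then $\Theta(\ovl z)=(\vth\ga,-\vth x)$.
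\end{lemma}
\begin{proof}
Let $T=\Psi^{-1}(0,z)$. The triple
$\tilde T=(-\vth T_1,\vth T_2,-\vth T_3)$ is an instanton of weight
$0$, and $\vth T_2(0)-i\vth T_3(0)=\ovl z$. So
$\tilde T=\Psi^{-1}(0,\ovl z)$, which gives the first formula. The
instanton $R\tilde T$ is obtained from $RT$ by applying $\vth$ and
negating the last two components. The negation does not affect the
frame, and so the second formula follows from Corollary \ref{cor:Psi}.
\end{proof}

For $w\in\gR$ write $\Theta(w)=(\ga(w),\V(w))$. Explicitly,
\begin{equation}\label{eq:V}
\V(w)=w-\mu(w)-\ze(w).
\end{equation}
For a point $(\ga,x)$ of the space $\wh\fp$ defined in
(\ref{eq:phat}), we put
\begin{align*}
Y(\ga,x)
&=\KR\times_{\KR^\ga}\left(K^\ga\cdot x^\circ+\fn_\ga\cap\fp\right)\\
&=K\times_{K\cap Q_\ga}\left(K^\ga\cdot x^\circ+\fn_\ga\cap\fp\right).
\end{align*}
The first expression is a subset of $\wh\fp$. The second makes it a
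smooth complex algebraic variety. Note that $Y(0,x)=K\cdot x$. As
usual, a \emph{Nash} map is one which is real analytic and
semi-algebraic.

\begin{theorem}\label{thm:main}
Let $\gR$ be any real semisimple Lie algebra.
\begin{itemize}
\item[\rm(i)] The map $w\mapsto(\ga(w),\V(w))$ is a
$(\KR\times\RP)$-equivariant semi-algebraic homeomorphism of $\gR$
onto $\wh\fp$. The elements $w$ and $i\ga(w)+\V(w)^\circ$ are
$G$-conjugate.
\item[\rm(ii)] The Triple Sum Formula {\rm(\ref{eq:triple})} and the
H\"older estimate {\rm(\ref{eq:holder})} hold on all of $\gR$.
\item[\rm(iii)] The homeomorphism restricts to a Nash diffeomorphism
of each orbit $\GR\cdot w$ onto $Y(\ga(w),\V(w))$, which carries the
KKS form to a Kaehler form.
\item[\rm(iv)] On each nilpotent orbit, $\ga=0$ and $\V$ is the Vergne
diffeomorphism.
\end{itemize}
\end{theorem}
\begin{proof}
(i) By Lemma \ref{lem:conj}, $\Theta$ maps $\gR$ onto the fixed set of
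$(\ga,x)\mapsto(\vth\ga,-\vth x)$ in $\wh\fg'$. This set is $\wh\fp$.
Now apply Theorem \ref{thm:Theta}.

(ii) Lemma \ref{lem:conj} gives $\ze(w)\in\fu\cap\fp=i\pR$, while
$w-\mu(w)\in\pR$. So $\ovl{\V(w)}=w-\mu(w)+\ze(w)$, and adding this to
(\ref{eq:V}) gives (\ref{eq:triple}). The estimate follows from
(\ref{eq:V}) and Theorem \ref{thm:holder}.

(iii) Let $\cO=G\cdot w$ and $\Theta(w)=(\ga,x)$. The diffeomorphism
$\cO\to\wh\cO$ intertwines two analytic involutions. So it induces a
Nash diffeomorphism of their fixed manifolds $\cO\cap\gR$ and
$\wh\cO\cap\wh\fp$. We identify the connected components.

The tangent space of a fixed manifold consists of the fixed tangent
vectors. For $\cO\cap\gR$ at $w$ it is $[\fg,w]\cap\gR=[\gR,w]$, and so
the components of $\cO\cap\gR$ are $\GR$-orbits. In the same way the
components of $(U\cdot\ga)\cap i\kR$ are $\KR$-orbits, and those of
$(G^\ga\cdot x^\circ)\cap\fp$ are orbits of the connected group
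$K^\ga$. By (\ref{eq:Ohat}), the part of $\wh\cO\cap\wh\fp$ lying over
$\KR\cdot\ga$ is the homogeneous bundle with fiber
\[
\left((G^\ga\cdot x^\circ)\cap\fp\right)+(\fn_\ga\cap\fp).
\]
Hence the component through $(\ga,x)$ is $Y(\ga,x)$. It is a complex
submanifold of $\wh\cO$, and $\Re\Sigma$ restricts to the KKS form of
$\GR\cdot w$. So the Kaehler property follows from Theorem
\ref{thm:Theta}.

(iv) We have $\ga=0$ by (i). For nilpotent $w$, Kronheimer's instanton
tends to $0$, so it has weight $0$ and equals $\Psi^{-1}(0,w)$. In the
normalization of \cite[\S7]{Br}, Vergne's map sends $T_2(0)+iT_3(0)$
to $-T_1(0)+iT_3(0)$. This is (\ref{eq:V}).
\end{proof}

The next result extends the theorem of Chen and Nadler \cite{CN} to
all types, and adds the H\"older estimates.

\begin{corollary}\label{cor:KS}
The map $\V$ restricts to semi-algebraic homeomorphisms
\[
\gR'\to\fp'\qquad\hbox{and}\qquad \cN_\R\to\cN_\fp .
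\]
They preserve $G$-conjugacy classes, and they send $\GR$-orbits onto
$K$-orbits by Nash diffeomorphisms. The inverse is
$x\mapsto\ze(x)+\half(x+\ovl x)$, and it also satisfies
{\rm(\ref{eq:holder})}.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}(i), $\ga(w)=0$ if and only if $w\in\gR'$,
and then $\V(w)$ is $G$-conjugate to $w$. In this case the instanton
$R\,\Psi^{-1}(0,w)$ has weight $0$ and first component $\mu(w)$. So
$\ze(\V(w))=\mu(w)$. The formula for the inverse now follows from
(\ref{eq:triple}), and the estimate from Theorem \ref{thm:holder}.
\end{proof}

Taking closures in Theorem \ref{thm:main}, we can extend Brylinski's
description \cite[\S9]{Br} of the Hamiltonian functions
$\phi^v(w)=(v,w)$ to every orbit and across its boundary.

\begin{corollary}\label{cor:closure}
Let $\OR$ be any adjoint orbit of $\GR$, and let
$(\ga,x)\in\Theta(\OR)$. Then $\Theta$ is a $\KR$-equivariant
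semi-algebraic homeomorphism from the closure of $\OR$ onto the
complex algebraic variety
\[
K\times_{K\cap Q_\ga}
\left(\mathop{\rm cl}(K^\ga\cdot x^\circ)+\fn_\ga\cap\fp\right).
\]
For $v\in\pR$, the function $\phi^v$ becomes the real part of a
regular function on this variety, namely $f^v=(v,\V(\cdot))$.
\end{corollary}
\begin{proof}
Since $\KR$ is compact, the displayed variety is the closure of
$Y(\ga,x)$ in $\wh\fp$. Its projection to $\fp$ is regular. Pairing
(\ref{eq:triple}) with $v$ gives $\phi^v=\Re f^v$.
\end{proof}

We give one application to sheaves. Assume $\pR\ne0$, and let $a$ be a
regular element of a maximal abelian subspace of $\pR$. It determines
a minimal parabolic subgroup $P_\R$, whose Lie algebra has nilradical
$\fn_\R$. Let $\pi:\GR\times_{P_\R}\fn_\R\to\cN_\R$ be the real
Springer map, and let $j:\RP(K\cdot a)\to\fp'$ be the inclusion. Up to
a shift, $(Rj_*\C)|_{\cN_\fp}$ is the nearby cycles sheaf of Grinberg
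\cite{Gr}. The following formula was conjectured by Chen, Vilonen and
Xue. It is proved for the classical types in \cite{CN}, and we follow
the same route from the homeomorphism.

\begin{corollary}\label{cor:nearby}
In all types, $(Rj_*\C)|_{\cN_\fp}\simeq\V_*R\pi_*\C$.
\end{corollary}
\begin{proof}
The constant instanton $(0,0,-ia)$ shows that $\V(a)=a$. So $\V$
identifies $j$ with the inclusion of $\RP(\GR\cdot a)$ in $\gR'$. The
action map
\[
\GR\times_{P_\R}(\R_{\ge0}\,a+\fn_\R)\to\gR'
\]
is proper, and its source is a manifold with boundary. It maps the
interior homeomorphically onto $\RP(\GR\cdot a)$. The boundary is the
inverse image of $\cN_\R$, and there the map is $\pi$. The direct
image of the constant sheaf from the interior of a manifold with
boundary is the constant sheaf. So the formula follows by proper base
change.
\end{proof}

\begin{example}\label{ex:sl2}\rm
Let $\gR=\mathfrak{sl}(2,\R)$ and
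$E=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Write
$w\ne0$ as $cE+P$, where $P$ is symmetric with eigenvalues $\pm r$,
$r\ge0$. The instanton of $w$ has $T_1,T_2,T_3$ proportional to
$iEP,E,iP$, and Lemma \ref{lem:basic} gives
$|T_1|=\min(|T_2|,|T_3|)$. We find
\[
\V(w)=P-\frac{ic}{\max(|c|,r)}\,EP,\qquad
i\ga(w)=\mathop{\rm sgn}(c)\sqrt{\max(c^2-r^2,0)}\;E .
\]
The region $|c|\le r$ goes to $\fp'$. Each elliptic orbit goes to a
copy of one of the two isotropic lines of $\fp$, and $\ga$ records
which orbit it is.
\end{example}

\section{The H\"older Exponent}\label{sec:7}

The map $\V$ of Example \ref{ex:sl2} is Lipschitz. In this section we
show that, in higher rank, the exponent in (\ref{eq:holder}) has the
correct order of magnitude.

\begin{proposition}\label{prop:sharp}
Let $\gR$ be split and simple. Suppose that $\V$ is H\"older
continuous of exponent $\eta$ on bounded subsets of $\cN_\R$. Then
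$\eta\le2/(h-1)$. For $\gR=\mathfrak{sl}(n,\R)$ we have $\eta\le2/n$.
\end{proposition}
\begin{proof}
Take $\fa\subset\pR$, and choose simple root vectors $e_j\in\gR$ with
$[e_j,e_j^*]=\al_j^\vee$. Fix $k$ and write $\varpi_k=\sum m_j\al_j$,
so that all $m_j>0$. Put $m=\sum m_j$. For $0\le s\le1$ consider the
nilpotent element
\[
w_s=se_k+\sum_{j\ne k}e_j .
\]
We have $\Ad(e^{i\theta\rv})w_s=e^{i\theta}w_s$. Also
$\ze(e^{i\theta}z)=\ze(z)$, by rotation about the first axis. So
$\ze(w_s)$ commutes with $\rv$. The instanton of $w_s$ therefore has
$H\in\fa$ and $\be=\sum b_je_j$, where
\[
\dot b_j=-\al_j(H)\,b_j,\qquad \dot H=-\half\sum_jb_j^2\,\al_j^\vee .
\]

The function $f=\varpi_k(H)$ satisfies $\dot f=-\half b_k^2$ and tends
to $0$. So $f=0$ if $s=0$, and $0<f(t)\le f(0)$ if $s>0$. The limit
$\tau_2+i\tau_3$ is both nilpotent and semisimple, so it vanishes.
Applying (\ref{eq:decay}) to rotations of the instanton, we get
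$b_j(t)\le C/t$. Hence for $s>0$
\[
Ct^{-m}\ \ge\ \prod_jb_j(t)^{m_j}
=s^{m_k}\exp\Big(-\int_0^tf\Big)\ \ge\ s^{m_k}e^{-tf(0)} .
\]
Taking $t=1/f(0)$, we obtain
\[
s^{m_k/m}\le Cf(0)\le C|\ze(w_s)-\ze(w_0)|\le C|\V(w_s)-\V(w_0)| .
\]
Therefore $\eta\le m_k/m$.

For $\mathfrak{sl}(n,\R)$ and $k=1$ this ratio is $2/n=2/h$. In every
other type the highest root is a multiple of some $\varpi_k$. It has
height $h-1$ and contains $\al_k$ with coefficient $2$, so the ratio is
$2/(h-1)$.
\end{proof}

Thus for split simple $\gR$ the best exponent on $\cN_\R$ lies between
$1/h$ and $2/(h-1)$. In particular, the Vergne homeomorphism of a
split simple algebra of rank at least $2$ is not Lipschitz.

\end{document}
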